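\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathfrak d}\newcommand{\cE}{\mathcal E}\newcommand{\cC}{\mathcal C}\newcommand{\cT}{\mathcal T}\newcommand{\cM}{\mathcal M}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Failure of modified scattering on $\R\times\T^d$]{Failure of modified scattering for large solutions of the cubic Schr\"odinger equation on product spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hani, Pausader, Tzvetkov and Visciglia proved that small localized solutions of the defocusing cubic Schr\"odinger equation on $\R\times\T^d$ are asymptotic to solutions of its resonant system. We show that for $2\le d\le4$ this is false without smallness. We construct regular, localized, dispersing solutions, with arbitrarily small Sobolev norm, that are not asymptotic to any resonant orbit under any change of time. On an interval of velocities they move their whole mass back and forth between two pairs of Fourier modes, at times $t_{k+1}=t_k^{q+o(1)}$ with an explicit $q>1$. Even the logarithmic time averages of the spectrum fail to converge.
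\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the behavior as $t\to+\infty$ of solutions to
\begin{equation}\label{NLS}
(i\partial_t+\Delta)U=|U|^2U,\qquad (x,y)\in\R\times\T^d .
\end{equation}
For small localized data, only the resonant interactions between periodic modes affect this behavior. We prove that for large data the nonresonant ones can decide it.

\subsection{Motivation and background}

On the line, the cubic nonlinearity is of long range, and small localized solutions scatter after a logarithmic phase correction \cite{Oz,HN}. Deift and Zhou \cite{DZ} removed the smallness assumption in the defocusing case by inverse scattering. The large data results that avoid integrability concern prescribed final states \cite{KM,SW}, rapidly oscillating data \cite{CN}, or solutions assumed to decay at the linear rate \cite{GO}. Localization is needed: Chen \cite{Ch1} found data of infinite variance for which the usual phase correction fails, although the amplitude still converges.

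For $1\le d\le4$, Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} replaced the phase correction by the flow of the resonant system
\begin{equation}\label{RS}
i\partial_\tau\widehat G_p(\xi)=\sum_{\substack{p_1-p_2+p_3=p\\|p_1|^2-|p_2|^2+|p_3|^2=|p|^2}}\widehat G_{p_1}(\xi)\overline{\widehat G_{p_2}(\xi)}\,\widehat G_{p_3}(\xi).
\end{equation}
They showed that if $U(0)$ is small in a weighted Sobolev space, then
\begin{equation}\label{MS}
\|U(t)-e^{it\Delta}G(\pi\ln t)\|_{H^{30}}\to0
\end{equation}
for some solution $G$ of \eqref{RS}. Their method has been extended to other transverse operators \cite{GPT,HT,WY,CS}, always for small data. Their main application was the existence of unbounded Sobolev orbits, which has since been obtained on $\T^2$ itself \cite{Ch2}.

The large data problem remained open. The introduction of \cite{HPTV} proposes the heuristic that global solutions at this power exhibit modified scattering, and asks in which topology the theorem should hold. A positive answer is plausible. It is true for $d=0$, and the nonresonant terms are formally smaller than the resonant ones by a power of $t$, whatever the amplitude.

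\subsection{Statement of the results}

The answer is negative in each dimension $d\ge2$ covered by \cite{HPTV}. For $G(0)\in H^1$, the system \eqref{RS} is solved globally for almost every $\xi$ by \cite[Lemma 4.1]{HPTV}.

\begin{theorem}\label{main}
Let $2\le d\le4$, $m\ge3$ and $\varepsilon>0$. There is a solution $U\in C([0,\infty);H^m(\R\times\T^d))$ of \eqref{NLS} such that
\[
\la x\ra^mU(0)\in L^2,\qquad \|U(0)\|_{H^m}\le\varepsilon,\qquad \sup_{t\ge0}\big(\|U(t)\|_{H^m}+t^{1/4}\|U(t)\|_{L^4}\big)<\infty,
\]
and with the following property. There is no solution $G$ of \eqref{RS} with $G(0)\in H^1$, and no function $\tau(t)\to+\infty$, for which
\begin{equation}\label{noMS}
\|U(t)-e^{it\Delta}G(\tau(t))\|_{H^1}\to0\qquad\text{as }t\to+\infty .
\end{equation}
\end{theorem}

We can describe what the solution does. Let $Q_1=\{(0,0),(1,1)\}$ and $Q_2=\{(1,0),(0,1)\}$ be the diagonals of the unit square in $\Z^2\subset\Z^d$. For an interval $I$, set
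\[
M_j(t)=\frac{\pi}{|I|}\int_I\sum_{p\in Q_j}|\widehat U_p(t,\xi)|^2d\xi .
\]

\begin{theorem}\label{flips}
Let $\rho_0>2/\sqrt3$. The solution in Theorem \ref{main} can be chosen with $\pi\sup_\xi\sum_p|\widehat U_p(0,\xi)|^2\le\rho_0+\varepsilon$, and so that the following holds for some interval $I$ and some $\rho_*$ with $|\rho_*-\rho_0|\le\varepsilon$ and $\lambda:=\frac{\sqrt3}2\rho_*>1$.
\begin{enumerate}
\item $M_1+M_2\to\rho_*$, and the mass carried over $I$ by all other modes tends to zero.
\item There are times $t_k\to\infty$ with
\[
\frac{\ln t_{k+1}}{\ln t_k}\to\frac{\lambda}{\lambda-1}
\]
such that $M_1(t)-M_2(t)=(-1)^k\rho_*+o(1)$ as $\min(t/t_k,\,t_{k+1}/t)\to\infty$.
\item As $T\to\infty$, the averages $\frac1{\ln T}\int_1^T(M_1-M_2)\frac{dt}t$ have upper limit $\rho_*/(2\lambda-1)$ and lower limit $-\rho_*/(2\lambda-1)$.
\end{enumerate}
\end{theorem}

\subsubsection{Comments}
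\begin{itemize}
\item For large $m$, the data belong to the space $S^+$ of \cite{HPTV}. So the smallness in \eqref{MS} cannot be dropped, and it cannot be measured in an unweighted Sobolev norm. No version of \eqref{MS} can cover all data with $\sup_\xi\sum_p|\widehat U_p(0,\xi)|^2\le a$ once $a>2/(\sqrt3\pi)$.
\item Unlike in \cite{Ch1}, the data are localized and the failure is visible in the modulus of the Fourier transform.
\item The solutions are special. We do not decide whether \eqref{MS} holds for generic large data, nor whether convergence in $L^2$ alone can fail. We also leave open the case $d=1$, where \eqref{RS} has no hyperbolic orbits.
\end{itemize}

\subsection{Overview of proof}

\subsubsection{The mechanism}
On the four modes $Q_1\cup Q_2$, and under a symmetry, \eqref{RS} is an Euler top. It has two saddles joined by heteroclinic orbits, the ones used in \cite{CKSTT2}. At density $\rho$ the saddles have exponent $\lambda=\frac{\sqrt3}2\rho$ in the time $\tau=\ln t$.

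The nonresonant terms add a perturbation of size $e^{-\tau}$, and we find that it increases the energy of the top. An orbit whose energy converges to that of the saddles must therefore be about $e^{-\tau_{k+1}}$ below this level before a passage at time $\tau_{k+1}$. The same deficit is of order $e^{-\lambda(\tau_{k+1}-\tau_k)}$, by hyperbolicity. When $\lambda>1$, the two relations are compatible with infinitely many passages. A resonant orbit on this energy level makes at most one.

It is known that decaying perturbations are shadowed when they decay faster than the expansion rate \cite{BH}. Geometric sojourn times without time averages occur in Bowen's dissipative example \cite{Ta}.

\subsubsection{Realizing the orbit}
The main difficulty is to make a solution of finite mass follow this unstable orbit for all time on an interval of velocities. Near the ends of the interval the amplitude is large and we cannot describe the dynamics. We only know polynomial bounds there, so the linearized flow might grow like $\exp(t^{1/3})$.

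We do not try to control that region. We write the solution as a slow part, solved forward in time, plus a very small part $Z$, solved backward from infinity. The slow part is held on the desired orbit by an artificial damping, supported on a slowly shrinking interval. The opposite of the damping term is put in the equation for $Z$, so the sum solves \eqref{NLS} exactly. A phase space cutoff lets $Z$ interact with the slow part only where this is stable: over the interval, where the amplitude is bounded, and at frequencies where the linearized energy is coercive.

Several tools are borrowed. We use the classical iteration for slow manifolds \cite{Mac} and a quartic energy correction as in \cite{CKSTT1,PTV}. Closing a forward and backward scheme by a fixed point theorem follows stable manifold constructions such as \cite{Sch}.

\subsection*{Organization of the paper}
Section \ref{SN} fixes the variables. Section \ref{SS} eliminates the nonresonant modes to high order. Section \ref{SR} studies the resulting ordinary differential equation. Section \ref{SI} realizes its orbits in \eqref{NLS}, and Section \ref{SP} proves the theorems. Three elementary estimates are gathered in Section \ref{SA}.

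\section{Notations}\label{SN}

\subsection{Standard notations}
We take $\T=\R/2\pi\Z$ with normalized measure, and $\widehat f(\xi)=\frac1{2\pi}\int e^{-ix\xi}f\,dx$. The space $h^1$ consists of sequences with $\sum\la p\ra^2|a_p|^2<\infty$. We write
\[
N(W)=|W|^2W,\qquad N'(S)Z=2|S|^2Z+S^2\overline Z.
\]
The real linear operator $N'(S)$ is symmetric for $\Re\la\cdot,\cdot\ra$. Our solutions depend on two periodic variables only, so we construct them for $d=2$.

Let $c=(\frac12,\frac12)$. We work with even functions of $y$ whose frequencies lie in $\Z^2+c$. This class is preserved by $N$. On it, set
\[
A=-\Delta_y-\tfrac12=-\tfrac12(\Delta_z+1),\qquad z_1=\tfrac{y_1+y_2}2,\quad z_2=\tfrac{y_1-y_2}2 .
\]
The kernel of $A$ has the orthonormal basis $\sqrt2\cos z_1$, $\sqrt2\cos z_2$, and $A\ge2$ on its orthogonal complement. We identify $\ker A$ with $\C^2$. We denote by $\Pi$ the projection on $\ker A$, and put $\Pi^\perp=1-\Pi$ and $R(b)=\Pi N(b)$.

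\subsection{Self-similar variables}
For $t\ge1$ put
\begin{equation}\label{lens}
U(t,x,y)=t^{-1/2}e^{ix^2/4t}e^{i(c\cdot y-t)}\,W(t,x/t,y-2ct).
\end{equation}
Then $U$ is periodic in $y$. It solves \eqref{NLS} if and only if $W(t,v,y)$ solves
\begin{equation}\label{W}
(i\partial_t-H)W=t^{-1}N(W),\qquad H=\dd^2+A,\qquad \dd=-it^{-1}\partial_v .
\end{equation}
By the formula for the free kernel, the profile $\Phi=e^{-it\Delta}U$ satisfies
\begin{equation}\label{profile}
\widehat\Phi_p(t,\xi)=(i/\pi)^{1/2}\big[e^{i\partial_v^2/t}e^{itA}W\big]_{p-c}(t,2\xi).
\end{equation}
The two basis vectors of $\ker A$ correspond to the modes $Q_1$ and $Q_2$.

\subsection{Norms}
We write $\|\cdot\|$ for the $L^2$ norm. For a fixed odd integer $m\ge3$, we use the time dependent norms
\[
\|W\|_{(j)}=\|(1+H)^{j/2}W\|,\qquad \|W\|_\Sigma=\|W\|_{(m)}+\|\la v\ra^mW\| .
\]
Sobolev embedding gives $\|W\|_{L^\infty}\lesssim t^{1/2}\|W\|_{(2)}$. Since $\partial_x$ acts on $W$ as $i(v/2+\dd)$, interpolation gives $\|U\|_{H^m}\lesssim\|W\|_\Sigma$.

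\section{Structure of the nonlinearity}\label{SS}

For $b:\R\to\C^2$, a \emph{monomial} is an expression
\[
t^{-j}e(y)\prod_{k=1}^{2l+1}\dd^{a_k}w_k,\qquad 1\le l\le j,\qquad w_k\in\{b_1,b_2,\overline b_1,\overline b_2\},
\]
where $e$ is a trigonometric polynomial in our class. Its \emph{order} is $j+\frac12\sum a_k$.

\begin{lemma}\label{slow}
For every $n\ge2$ there is a finite sum of monomials $h(t,b)$, with $\Pi h=0$, such that
\[
E(t,b):=(i\mathsf D_t-H)h-t^{-1}\Pi^\perp N(b+h)
\]
is a finite sum of monomials of order at least $n$. Here $\mathsf D_t$ is the total time derivative computed from $i\partial_tb=\dd^2b+t^{-1}\Pi N(b+h)$. Moreover, $h=-t^{-1}A^{-1}\Pi^\perp N(b)$ up to monomials of order at least $2$.
\end{lemma}

\begin{proof}
For $h=0$ the error $E$ has order $1$. Suppose it has order at least $k$, and add $A^{-1}E$ to $h$. The term $-Ah$ then cancels the old error. Every other change comes from $A^{-1}E$ by applying $\mathsf D_t$ or $\dd^2$, or by multiplying it by $t^{-1}$ and further factors. Each of these operations raises the order by at least one.
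\end{proof}

For $b$ independent of $v$, and $\tau=\ln t$, we obtain the \emph{reduced equation}
\begin{equation}\label{red}
i\partial_\tau b=\Pi N\big(b+h(e^\tau,b)\big),\qquad b(\tau)\in\C^2 .
\end{equation}
We express it in the variables
\[
\rho=|b_1|^2+|b_2|^2,\qquad D=|b_1|^2-|b_2|^2,\qquad X+iY=2\overline b_1b_2,\qquad \sigma^2=X^2+Y^2=\rho^2-D^2 .
\]

\begin{lemma}\label{ham}
For bounded $b$, equation \eqref{red} has the form
\[
i\partial_\tau b_j=\partial_{\overline b_j}\big(P-e^{-\tau}K\big)+O(e^{-2\tau}|b_j|),
\]
where
\[
P=\frac34\rho^2+\frac{3X^2-Y^2}8,\qquad K=\frac{\rho^3}{16}+\frac{\rho(33X^2+Y^2)}{64}.
\]
\end{lemma}

\begin{proof}
Put $P=\frac12\int|b|^4dy$ and $K=\la A^{-1}\Pi^\perp N(b),N(b)\ra$. Then $R=\partial_{\overline b}P$, and the symmetry of $N'(b)$ gives $\Pi N'(b)A^{-1}\Pi^\perp N(b)=\partial_{\overline b}K$. This identifies the first two terms. The construction of $h$ commutes with the translations $z_j\mapsto z_j+\pi$, which change the sign of $b_j$ alone. So the $j$th component of the remainder vanishes with $b_j$.

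Next,
\[
2P=\tfrac32(|b_1|^4+|b_2|^4)+4|b_1b_2|^2+2\Re(b_1^2\overline b_2^2),
\]
which is the stated value. The function $\Pi^\perp N(b)$ is the sum of
\[
\tfrac{\sqrt2}2|b_1|^2b_1\cos3z_1+\sqrt2\,(2|b_1|^2b_2+b_1^2\overline b_2)\cos2z_1\cos z_2
\]
and the same expression with the indices exchanged. The eigenvalues of $A$ on these two terms are $4$ and $2$. Therefore
\[
K=\tfrac1{16}(|b_1|^6+|b_2|^6)+\tfrac1{16}\rho(9X^2+Y^2),
\]
and $|b_1|^6+|b_2|^6=\rho^3-\frac34\rho\sigma^2$.
\end{proof}

\section{The resonant system}\label{SR}

\subsection{Resonant orbits on the separatrix}
Let $\eta_\pm=\sqrt3X\mp Y$, so that $\eta_+\eta_-=3X^2-Y^2$. The equation $ib'=R(b)$ conserves $\rho$ and gives
\begin{equation}\label{top}
\eta_\pm'=\pm\tfrac{\sqrt3}2D\eta_\pm,\qquad D'=\tfrac1{2\sqrt3}(\eta_-^2-\eta_+^2).
\end{equation}
An orbit with $\eta_+\eta_-=0$ is either a pole $\sigma=0$, or a heteroclinic orbit along which $D$ moves strictly monotonically from one of the values $\pm\rho$ to the other.

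\begin{lemma}\label{rigid}
Let $a\in C(\R;h^1(\Z^d))$ solve \eqref{RS} for one value of $\xi$. Suppose there are times $\tau_j$ and bounded $b^{(j)}\in\C^2$, with $3X^2-Y^2\to0$, such that the $h^1$ distance from $a(\tau_j)$ to the Fourier coefficients of $e^{ic\cdot y}b^{(j)}$ tends to zero. Then $\sum_{Q_1}|a_p|^2-\sum_{Q_2}|a_p|^2$ has a limit as $\tau\to+\infty$.
\end{lemma}

\begin{proof}
Mass, momentum, kinetic energy and the Hamiltonian are conserved \cite[Section 4]{HPTV}. We evaluate them along $\tau_j$, regarding $c$ as a point of $\R^d$. First,
\[
\sum_p\big(|p-c|^2-\tfrac12\big)|a_p|^2=0 .
\]
The weight is nonnegative on $\Z^d$ and vanishes only on $Q_1\cup Q_2$. So $a$ is supported on the square at all times.

Next, $\sum(p-c)|a_p|^2=0$, so opposite vertices have equal moduli. After a translation in $y$, the vector $a(0)$ therefore corresponds to an element of $\ker A$, and it evolves by $ib'=R(b)$. The values of the mass and the Hamiltonian give $\eta_+\eta_-=0$. Hence $D$ converges.
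\end{proof}

\subsection{Special dynamics of the reduced equation}

\begin{proposition}\label{orbit}
Let $\rho_0>2/\sqrt3$ and let $T$ be large. Equation \eqref{red} has a solution $b_*$ on $[T,\infty)$ with
\[
\rho=\rho_0+O(e^{-2T}),\qquad \rho\to\rho_*,\qquad 3X^2-Y^2\to0,
\]
along which $D$ has infinitely many zeros $\tau_k\to\infty$. With $\lambda=\frac{\sqrt3}2\rho_*$ and a suitable numbering, $\tau_{k+1}/\tau_k\to\lambda/(\lambda-1)$, and $D(\tau)-(-1)^k\rho_*\to0$ as $\min(\tau-\tau_k,\tau_{k+1}-\tau)\to\infty$.
\end{proposition}

\begin{proof}
Consider the solutions with $\rho(T)=\rho_0$. Lemma \ref{ham} gives $\rho'=O(e^{-2\tau})$, so they are global. It also shows that the equations for $\eta_\pm$ in \eqref{top} hold up to $O(e^{-\tau}\sigma)$, and that
\[
\cE=\frac{3X^2-Y^2}8-e^{-\tau}\frac{\rho(33X^2+Y^2)}{64}
\]
satisfies
\begin{equation}\label{mono}
\cE'=e^{-\tau}\frac{\rho(33X^2+Y^2)}{64}+O(e^{-2\tau}\sigma^2)\simeq e^{-\tau}\sigma^2 .
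\end{equation}
Thus $\cE$ increases to a limit $\cE_\infty$ that depends continuously on $b(T)$. For large $T$ this limit takes both signs on the connected sphere $\rho(T)=\rho_0$. Let $b_*(T)$ be a boundary point of the set $\{\cE_\infty<0\}$. Then $\cE_\infty=0$ for $b_*$.

\emph{Hyperbolicity.} On $\{\sigma\le\delta\}$ put $\mu=\operatorname{sign}(D)(\eta_+^2-\eta_-^2)$. Then
\begin{equation}\label{mu}
\mu'=\big(\sqrt3\rho+O(\delta^2+e^{-\tau})\big)(\eta_+^2+\eta_-^2).
\end{equation}
Fix $1<\lambda'<\frac{\sqrt3}2\rho_0$. For small $\delta$ and large $T$ we have $\mu'\ge2\lambda'|\mu|$ and $\mu'\simeq\sigma^2$. If $\sigma\le\delta$ on $[\alpha,\alpha']$, it follows that on this interval
\begin{equation}\label{hyp}
|\mu(\tau)|+\int_\tau^{\min(\tau+1,\alpha')}\sigma^2\lesssim e^{-2\lambda'(\tau-\alpha)}+e^{-2\lambda'(\alpha'-\tau)} .
\end{equation}
In particular, a solution that stays in $\{\sigma\le\delta\}$ for all large times has $\sigma\to0$ and $\cE_\infty=0$.

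\emph{The orbit $b_*$ does not converge to a pole.} Suppose instead that $\sigma\le\delta/2$ along $b_*$ for $\tau\ge\alpha$. Take solutions with $\cE_\infty<0$ whose data tend to $b_*(T)$. Each reaches $\sigma=\delta$ at a first time $\alpha'>\alpha$, and $\alpha'\to\infty$.

Since $|\sigma'|\lesssim\sigma$, integrating \eqref{mono} over $[\alpha',\alpha'+1]$ gives $-\cE(\alpha')\gtrsim e^{-\alpha'}$. By monotonicity, $\sigma^2\gtrsim|\cE|\gtrsim e^{-\alpha'}$ throughout $[\alpha,\alpha']$. At the midpoint, \eqref{hyp} now yields $e^{-\alpha'}\lesssim e^{-\lambda'(\alpha'-\alpha)}$. This is impossible because $\lambda'>1$.

\emph{The zeros of $D$.} Every limit of time translates of $b_*$ solves \eqref{top} with $\eta_+\eta_-=0$, so it is a pole or a heteroclinic orbit. We have just seen that $b_*$ does not stay near a pole. Hence $D$ has infinitely many zeros $\tau_k$, the large ones are simple, and $\tau_{k+1}-\tau_k\to\infty$. Also $\sigma\to0$ as the distance to the zeros tends to infinity.

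Let $[\alpha,\alpha']$ be the maximal interval around $\frac12(\tau_k+\tau_{k+1})$ on which $\sigma\le\delta$. Its ends are within $O_\delta(1)$ of $\tau_k$ and $\tau_{k+1}$, and $-\mu(\alpha)\simeq\mu(\alpha')\simeq\delta^2$. Let $\cE_0$ be the value of $\cE$ when $\mu$ vanishes. By \eqref{mono} and \eqref{mu}, $\cE-\cE_0=O(e^{-\alpha}|\mu|)$. Therefore, as $k\to\infty$,
\[
\eta_+^2+\eta_-^2=(\mu^2+4\eta_+^2\eta_-^2)^{1/2}=(1+o(1))(\mu^2+256\,\cE_0^2)^{1/2}.
\]
Integrating $d\mu/\mu'$ gives
\[
\alpha'-\alpha=(\lambda+O(\delta^2)+o(1))^{-1}\ln|\cE_0|^{-1}+O_\delta(1).
\]

Finally, $|\cE_0|$ is the integral of \eqref{mono} from the zero of $\mu$ to infinity. The part over $[\alpha',\infty)$ is comparable to $e^{-\alpha'}$. In the remaining part, $\sigma^2\lesssim|\cE_0|+e^{-2\lambda'(\alpha'-\tau)}$, so it contributes $o(|\cE_0|)+O(e^{-\alpha'})$. Thus $\ln|\cE_0|^{-1}=\tau_{k+1}+O_\delta(1)$. As $\delta$ is arbitrary, $\lambda(\tau_{k+1}-\tau_k)=(1+o(1))\tau_{k+1}$.
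\end{proof}

\section{Realization of the reduced dynamics}\label{SI}

From now on we regard $b_*$ as a function of $t=e^\tau$.

\begin{theorem}\label{real}
Let $m\ge3$ be odd, let $M\ge1$, and let $n$ be a sufficiently large even integer. Let $b_*$ be any solution of \eqref{red} with $|b_*|\le M$ for large $t$. Let $0<r<1$, and let $\zeta\in C_c^\infty((-4r,4r);[0,1])$ equal $1$ on $[-3r,3r]$.

For every large $t_0$, there are a solution $W\in C([t_0,\infty);H^m)$ of \eqref{W} and a $\C^2$-valued function $b$, with $b(t_0)=\zeta b_*(t_0)$, such that
\[
\|W\|_\Sigma+\|W\|_{L^4}+t^{1/2}\|\dd b\|\lesssim1,\qquad \|W-b\|_\Sigma\lesssim t^{-2/3},\qquad \|b-b_*\|_{L^2(-r,r)}\le t^{-10}.
\]
Moreover, $\|\partial_v(W-b)(t_0)\|\lesssim t_0^{-1}$.
\end{theorem}

In the proof, implicit constants may depend on $m,M,n,\zeta$ but not on $t_0$. Exponents denoted by $C$ depend only on $m$ and $M$. We choose $n$ large compared with these exponents, and then $t_0$ large.

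\subsection{A forward and a backward equation}
Set
\[
\beta=t^{1/6},\qquad \kappa_0=t^{-1/7},\qquad \kappa_1=t^{-1/100},\qquad \kappa_2=t^{-1/50},\qquad \nu=(\kappa_0/\kappa_1)^n .
\]
The shrinking interval is described by the coordinate
\[
s(t,v)=t^{0.345}\big(|v|-r-t^{-0.005}\big),\qquad\text{for which}\qquad t\partial_ts=0.345\,s+0.005\,t^{0.34}.
\]
We use three smooth monotone functions of $s$:
\begin{itemize}
\item the damping $\Gamma=t^{0.34}\gamma(s)$, where $\gamma=1$ for $s\le1$ and $\gamma=0$ for $s\ge2$;
\item the cutoff $\theta(s)$, equal to $0$ for $s\le6$ and to $1$ for $s\ge7$;
\item the weight $\omega=t^{-\varphi(s)}$, where $\varphi=0$ for $s\le0$ and $\varphi=s$ for $s\ge1$.
\end{itemize}
Let $\psi_0\in C_c^\infty((-2,2);[0,1])$ equal $1$ on $[-1,1]$, and put
\[
\psi=e^{-\dd^n},\qquad \psi_2=\psi_0(\dd/\kappa_2),\qquad \chi=1-\theta\psi_2\Pi\theta .
\]
The operator $\chi$ is self-adjoint and bounded for all our norms. It is the identity on the range of $\Pi^\perp$ and on functions supported in $\{s\le6\}$. Each $\dd^a\psi$ is a convolution at scale $1/t$ with an exponentially decaying kernel. It is therefore bounded on $L^p$, and on $L^2$ with the weights $\omega$ and $\la v\ra^m$.

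For $b$ with values in $\C^2$, write $u=b-b_*$ and $S=b+h(t,\psi b)$. We solve
\begin{align}
(i\partial_t-\dd^2)b&=t^{-1}\Pi N(S)-it^{-1}\Gamma u+f,\qquad b(t_0)=\zeta b_*(t_0),\label{fw}\\
(i\partial_t-H)Z&=t^{-1}\chi\big(N(S+\chi Z)-N(S)\big)+it^{-1}\Gamma u-\mathcal R,\label{bw}
\end{align}
with $Z$ decaying as $t\to\infty$, where
\begin{align*}
f&=t^{-1}(1-\chi^2)\big(N(S+\chi Z)-N(S)\big)-[i\partial_t-H,\chi]Z,\\
\mathcal R&=(i\partial_t-H)h(t,\psi b)-t^{-1}\Pi^\perp N(S).
\end{align*}
The term $f$ takes values in $\ker A$. We have $\chi\mathcal R=\mathcal R$ and $\chi(\Gamma u)=\Gamma u$. Applying $\chi$ to \eqref{bw} and adding \eqref{fw} shows that
\begin{equation}\label{sum}
W=S+\chi Z\quad\text{solves \eqref{W}.}
\end{equation}

Let $\cT$ be the set of $Z\in C([t_0,\infty);L^2)$ such that
\[
\|Z\|_{(1)}\le t^5\nu,\qquad \|Z\|_\Sigma\le t^{2m+10}\nu,\qquad \|\partial_tZ\|\le1 .
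\]
It is convex, and compact for locally uniform convergence in $L^2$. Given $Z\in\cT$, we solve \eqref{fw} and then a linear version of \eqref{bw}.

\subsection{The forward equation}

\begin{lemma}\label{forward}
For $Z\in\cT$, equation \eqref{fw} has a global solution, smooth in $v$, and
\begin{equation}\label{bb}
\|\la v\ra^mb\|+\|b\|_{L^4}+t^{1/2}\|\dd b\|\lesssim1,\qquad \|\dd^nb\|\le\kappa_0^n,\qquad \|\omega u\|\le\nu .
\end{equation}
Moreover $\|S\|_{L^\infty}\lesssim\beta$, $\|\partial_tS\|_{L^\infty}\lesssim t^{-0.21}$, and $|S|\le3M$ on $\{s\le7\}$.
\end{lemma}

\begin{proof}
The right side of \eqref{fw} is locally Lipschitz in every $H^j(\R)$, $j\ge1$, so local existence is standard. Let
\[
\mathcal G=t\|\dd b\|^2+\int P(b)\,dv+\|b\|^2 .
\]
We use a continuity argument. Assume the last two bounds in \eqref{bb}, and assume that $\mathcal G$ and $\|\la v\ra^mb\|$ exceed their initial values by at most $1$. The last two bounds hold at $t_0$ with room to spare.

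\emph{Consequences of the assumptions.} The inequality $\|b\|_{L^\infty}^3\lesssim\|b\|_{L^4}^2\|\partial_vb\|$ gives $\|b\|_{L^\infty}\lesssim\beta$. By interpolation, $\|\dd^jb\|\lesssim\min(\kappa_0^j,t^{-1/2})$ for $1\le j\le n$. Hence $\|\dd^jb\|_{L^\infty}\lesssim1$ for $1\le j<n$.

Put $F=\Pi N(S)-R(b)$. Lemma \ref{tame} gives, for $0\le j\le n$,
\begin{equation}\label{F}
\|\dd^jF\|\lesssim t^{-1}\beta^4\|\dd^jb\|,\quad \|\la v\ra^mF\|\lesssim t^{-1}\beta^4,\quad \|F\|\lesssim t^{-1}\beta^3,\quad \|F\|_{L^\infty}\lesssim t^{-1}\beta^5 .
\end{equation}
The third bound uses $\|b\|_{L^4}\lesssim1$. Lemma \ref{interp} gives
\begin{equation}\label{u}
\|\omega\dd^ju\|\lesssim\kappa_1^j\nu\quad(0\le j\le n),\qquad\text{and so}\qquad \|\Gamma u\|_\Sigma\lesssim t^{2.34}\nu .
\end{equation}

The commutator $[i\partial_t-H,\chi]$ has norm $O(t^{-0.655})$ on $L^2$. Each term of $f$ begins with $\theta$ or a derivative of $\theta$, followed by a projection to frequencies $|\dd|\le2\kappa_2$. Thus $f$ is supported in $\{s\ge6\}$, and
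\begin{equation}\label{f}
\|\dd^jf\|\lesssim\kappa_2^j\,t^{4.35}\nu\quad(j\ge0),\qquad \|\la v\ra^mf\|\lesssim t^{C}\nu .
\end{equation}
The following two consequences are the reason for our choice of cutoffs:
\begin{equation}\label{gain}
t\|\omega f\|\lesssim t^{-0.65}\nu,\qquad t\|\dd^nf\|\lesssim t^{5.35-n/100}\kappa_0^n .
\end{equation}

\emph{Energy and moments.} Write \eqref{fw} as $it\partial_tb=t\dd^2b+R(b)+J$, with $J=F-i\Gamma u+tf$. Then
\[
t\partial_t\mathcal G=-t\|\dd b\|^2+2\Im\la J,\,t\dd^2b+R(b)+b\ra .
\]
By \eqref{F}, \eqref{u}, \eqref{f} and $\|R(b)\|\lesssim\beta$, the last term is $O(t^{-1}\beta^4+t^C\nu)=O(t^{-1/3})$.

Since $\Im(R(b)\cdot\overline b)=0$ pointwise, we also have
\[
t\partial_t\|\la v\ra^mb\|^2\lesssim\|\la v\ra^{m-1}\dd b\|+t^{-1/3}\lesssim t^{-1/7}.
\]
Here we used $\|\la v\ra^{m-1}\partial_vb\|\lesssim\|\la v\ra^mb\|^{1-1/m}\|b\|_{H^m}^{1/m}$. Both quantities therefore increase by at most $O(t_0^{-1/7})$.

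\emph{High derivatives.} We have
\[
t\partial_t\|\dd^nb\|^2=-2n\|\dd^nb\|^2+2\Im\la\dd^n(R(b)+J),\dd^nb\ra .
\]
By \eqref{F} and \eqref{gain}, the terms $F$ and $tf$ contribute $O(t^{-1/3}\kappa_0^{2n})$. The leading contribution of the damping is $-2\int\Gamma|\dd^nb|^2\le0$. In its other contributions at least one derivative falls on $\Gamma$. They are $O(t^{0.34-0.655}\kappa_0^{2n-1})=O(t^{-0.17}\kappa_0^{2n})$.

We remove the contribution of $R(b)$ by adding $t^{-1}\cC(b)$, with $\cC$ from Lemma \ref{corr}. This correction is $O(t^{-1}\beta^2\kappa_0^{2n-2})$. We have
\[
\|R(b)+J\|_{L^\infty}\lesssim t^{0.34}\beta,\qquad \|\dd^{n-1}(R(b)+J)\|\lesssim t^{0.34}\kappa_0^{n-1}.
\]
The new errors are therefore $O(t^{-1+0.34}\beta^2\kappa_0^{2n-2})=O(t^{-0.04}\kappa_0^{2n})$. Consequently $\mathcal N=\kappa_0^{-2n}(\|\dd^nb\|^2+t^{-1}\cC(b))$ satisfies
\[
t\partial_t\mathcal N\le-\mathcal N+O(t^{-0.04}).
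\]
As $\mathcal N(t_0)$ is small, we obtain $\|\dd^nb\|\le\kappa_0^n/2$.

\emph{Distance to $b_*$.} Let $S_*=b_*+h(t,b_*)$. Since $\psi b_*=b_*$,
\[
(i\partial_t-\dd^2)u=t^{-1}\Pi\big(N(S)-N(S_*)\big)-it^{-1}\Gamma u+f .
\]
The mapping properties of $\dd^a\psi$ give $\|\omega(N(S)-N(S_*))\|\lesssim\beta^2\|\omega u\|$.

The function $t\partial_t\ln\omega$ is nonpositive, and is at most $-t^{0.34}$ for $s\ge1$. For $s\le1$ we have $\Gamma=t^{0.34}$. Finally $|\partial_v\ln\omega|\lesssim t^{0.345}\ln t$. Together with \eqref{u} and \eqref{gain}, this gives
\[
t\partial_t\|\omega u\|^2\le-2t^{0.34}\|\omega u\|^2+O\big((t^{0.335}\ln t+\beta^2)\nu^2\big).
\]
So $\|\omega u\|/\nu$ decreases whenever it is at least $1/2$. This closes the continuity argument.

\emph{The bounds on $S$.} By Lemma \ref{tame}, $\|S-b\|_{L^\infty}\lesssim t^{-1/2}$. By \eqref{u}, $|u|\lesssim t^8\nu$ on $\{s\le7\}$. Interpolating between $\|\dd b\|$ and $\|\dd^nb\|$, we get
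\[
\|\dd^2b\|_{L^\infty}^2\lesssim t\|\dd^2b\|\,\|\dd^3b\|\lesssim t^{-3/7+3/(2n-2)} .
\]
The other terms in $\partial_tb$ are $O(t^{-1/2})$ in $L^\infty$, and $\partial_t(S-b)=O(t^{-1/2})$ as well. Since $3/14>0.21$, the lemma follows for large $n$.
\end{proof}

\subsection{The backward equation}
Given $Z\in\cT$ and the corresponding $b$, set
\[
g=t^{-1}\chi\big(N(S+\chi Z)-N(S)-N'(S)\chi Z\big)+it^{-1}\Gamma u-\mathcal R .
\]

\begin{lemma}\label{source}
We have $\|g\|_{(m)}\lesssim t^{3.7}\nu$ and $\|\la v\ra^mg\|\lesssim t^5\nu$.
\end{lemma}

\begin{proof}
The first term is $O(t^C\nu^2)$ in $\Sigma$. The second is controlled by \eqref{u}.

To treat $\mathcal R$, put $b_\flat=\psi b$ and $S_\flat=b_\flat+h(t,b_\flat)$. Then
\[
(i\partial_t-\dd^2)b_\flat=t^{-1}\Pi N(S_\flat)+e+\psi(f-it^{-1}\Gamma u),
\]
where
\[
e=t^{-1}\psi\Pi\big(N(S)-N(S_\flat)\big)+t^{-1}(\psi-1)\Pi N(S_\flat)+i(\partial_t\psi)b .
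\]
Since $S-S_\flat=(1-\psi)b$, and the symbol of $1-\psi$ vanishes to order $n$, we have $\|e\|_{(j)}\lesssim\kappa_0^n$ for every $j$. Let $h'$ be the real linear differential of $h$ in $b$. By Lemma \ref{slow},
\[
\mathcal R=E(t,b_\flat)-t^{-1}\Pi^\perp\big(N(S)-N(S_\flat)\big)+ih'(t,b_\flat)\big[-i\big(e+\psi(f-it^{-1}\Gamma u)\big)\big].
\]

Consider a monomial of $E$. Either $j\ge n/4$, and then $t^{-j}\beta^{2l}\le t^{-n/6}$, or it contains at least $3n/2$ derivatives. In both cases Lemma \ref{tame} bounds its $\Sigma$ norm by $t^C\kappa_0^n$. For the weighted part, put $\la v\ra^m$ on the factor with the fewest derivatives. In the second case the others still carry at least $n$ derivatives, and we estimate their product in $L^\infty$.

The second term of $\mathcal R$ and the term containing $e$ are also $O(t^C\kappa_0^n)$ in $\Sigma$. Indeed, each is a product of at least three factors. We put the weight on a factor $b$ or $S$, and the small factor in $L^\infty$. These contributions are acceptable because $\kappa_0^n=t^{-n/100}\nu$.

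By \eqref{u} and \eqref{f}, the remaining term has $\|\cdot\|_{(m)}$ norm $O(t^{-1}\beta^2t^{4.35}\nu)$. Its weighted norm is $O(t^{-1}\beta\,t^{1/2}t^{4.35}\nu)$.
\end{proof}

\begin{lemma}\label{backward}
Let $\cM=H+t^{-1}\chi N'(S)\chi$. The equation
\begin{equation}\label{lin}
i\partial_tV=\cM V+g
\end{equation}
has a unique solution with $\|V\|_{(1)}=O(t^5\nu)$, and this solution belongs to $\cT$.
\end{lemma}

\begin{proof}
Let $\psi_3=\psi_0(4\dd/\kappa_2)$ and define
\[
\mathcal Q(V)=\Re\la\cM V,V\ra+\kappa_2^2\|\psi_3\Pi V\|^2 .
\]
Since $t^{-1}\beta^2\ll\kappa_2^2$, this is comparable to $\la(H+\kappa_2^2)V,V\ra$, with absolute constants. We claim that solutions of \eqref{lin} satisfy
\begin{equation}\label{Q}
\Big|\frac d{dt}\mathcal Q(V)^{1/2}\Big|\le\frac{C}{t}\mathcal Q(V)^{1/2}+O(\|g\|_{(1)}),
\end{equation}
where $C$ depends only on $M$. It is enough to check this for $g=0$.

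As $\cM$ is symmetric, the derivative of the first term of $\mathcal Q$ is $\Re\la(\partial_t\cM)V,V\ra$. We have $t\partial_tH=-2\dd^2$. By Lemma \ref{forward}, the rest of $t\partial_t\cM$ has norm
\[
O\big(t^{-1}\beta^2t^{0.345}+\beta\|\partial_tS\|_{L^\infty}\big)=o(\kappa_2^2).
\]
For the second term of $\mathcal Q$, note that $\psi_3\Pi$ commutes with $H$. It therefore suffices to bound $\psi_3\Pi\chi N'(S)$ on $L^2$ by a constant depending only on $M$. Write
\[
\psi_3\Pi\chi=\psi_3\Pi(1-\theta^2)+\Pi\psi_3\theta(1-\psi_2)\theta .
\]
On the support of $1-\theta^2$ we have $|S|\le3M$. The last operator is $O(t^{-k})$ for every $k$. Indeed, the symbols of $\psi_3$ and $1-\psi_2$ are supported at distance $t\kappa_2/2$ from each other in the frequency dual to $v$, while $\theta$ varies at frequency $t^{0.345}$. This proves \eqref{Q}.

Since $\nu=t^{-93n/700}$ and $n$ is large compared with $C$, we can integrate \eqref{Q} from infinity. Solving with zero data at time $T$ and letting $T\to\infty$ gives existence, and \eqref{Q} gives uniqueness. By Lemma \ref{source},
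\[
\|V\|_{(1)}\lesssim\kappa_2^{-1}t^{4.7}\nu=o(t^5\nu).
\]

For $1\le j\le(m-1)/2$, the function $V_j=H^jV$ solves \eqref{lin} with source
\[
H^jg+t^{-1}[H^j,\chi N'(S)\chi]V+i(\partial_tH^j)V .
\]
The last term only increases $C$ in \eqref{Q} by a multiple of $j$. The commutator has order $2j-1$. Its $\|\cdot\|_{(1)}$ norm, including the factor $t^{-1}$, is bounded by a constant times
\[
t^{-1}\beta^2\|V\|_{(2j)}\lesssim t^{-2}\|V\|_{(2j+1)}+t\|V\|_{(2j-1)} .
\]
The first of these terms is absorbed, because $\|V\|_{(2j+1)}\lesssim\kappa_2^{-1}\mathcal Q(V_j)^{1/2}+\|V\|_{(1)}$. By induction, $\|V\|_{(2j+1)}\lesssim t^{5+3j}\nu$. In particular $\|V\|_{(m)}\lesssim t^{2m+4}\nu$.

For the weight, we use Duhamel's formula from infinity for $i\partial_t-H$. The free flow from time $t'$ back to $t\le t'$ has norm $O((t'/t)^m)$ in $\Sigma$. Putting the weight on $S$, we get
\[
\|t^{-1}\chi N'(S)\chi V\|_\Sigma\lesssim t^{-1/3}\|V\|_{(m)}.
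\]
With Lemma \ref{source}, this gives $\|V\|_\Sigma\lesssim t^{2m+5}\nu$. Finally, \eqref{lin} gives $\|\partial_tV\|\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
We have defined a map $Z\mapsto V$ from $\cT$ to itself, and we check that it is continuous. If $Z_k\to Z$ in $\cT$, then the convergence holds locally uniformly in $H^{m-1}\subset L^\infty$. So the solutions of \eqref{fw} converge locally uniformly in every $H^j$, and the coefficients and sources in \eqref{lin} converge. By uniqueness, every limit point of the $V_k$ equals $V$.

The Schauder--Tychonoff theorem gives a fixed point, which solves \eqref{bw}. Define $W$ by \eqref{sum}. It is locally bounded in $H^m$, hence continuous in $H^m$ by the local theory for \eqref{W}. The stated bounds follow from \eqref{bb}, Lemma \ref{tame} and the definition of $\cT$. For the last one, note that $b(t_0)=\zeta b_*(t_0)$ has bounded derivatives in $v$.
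\end{proof}

\section{Failure of modified scattering}\label{SP}

\begin{proof}[Proof of Theorems \ref{main} and \ref{flips}]
We may increase $m$ and assume it is odd. Fix $\rho_0>2/\sqrt3$ and $M=2\sqrt{\rho_0}$. Take $n$ from Theorem \ref{real}, and then $b_*$ from Proposition \ref{orbit}. Choose $r$ small and then $t_0$ large. Let $U$ be given on $[t_0,\infty)$ by Theorem \ref{real} and \eqref{lens}. The solution we want is $U(\cdot+t_0)$. Since $e^{it_0\Delta}$ maps solutions of \eqref{RS} to solutions, the shift in time does not affect any of the asymptotic claims.

\emph{Size and decay.} The bounds in $H^m$ and $L^4$ and the localization follow from Theorem \ref{real}. As $t_0\to\infty$,
\[
\|U(t_0)\|_{H^m}\lesssim\|W(t_0)\|_\Sigma\le C\sqrt r+o(1),
\]
which is as small as we wish. Also $e^{i\partial_v^2/t_0}W(t_0)-\zeta b_*(t_0)\to0$ in $H^1_vL^2_y\subset L^\infty_vL^2_y$. By \eqref{profile}, this gives the bound on $\widehat U(t_0)$ in Theorem \ref{flips}.

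\emph{The profile on an interval.} Let $\zeta_1\in C_c^\infty((-r,r))$ equal $1$ on $[-r/2,r/2]$. As $t\to\infty$, we have $W-b\to0$ in $L^2_vH^1_y$, and
\[
\|[\zeta_1,e^{i\partial_v^2/t}]b\|\lesssim t^{-1}\|b\|_{H^1}\lesssim t^{-1/2}.
\]
Moreover $\zeta_1(b-b_*)\to0$ and $e^{i\partial_v^2/t}\zeta_1\to\zeta_1$ in $L^2$. With $I=[-r/4,r/4]$, formula \eqref{profile} gives
\begin{equation}\label{lim}
\widehat\Phi_p(t,\xi)-(i/\pi)^{1/2}\big[b_*(t)\big]_{p-c}\to0\qquad\text{in }L^2(I;h^1).
\end{equation}
Hence $M_1-M_2=D(b_*(t))+o(1)$. Statements (1) and (2) of Theorem \ref{flips} follow from Proposition \ref{orbit}, with $t_k=e^{\tau_k}$.

In the time $\tau=\ln t$, the function $D$ is asymptotically $\pm\rho_*$ on alternating intervals whose lengths have ratio tending to $q=\lambda/(\lambda-1)$. The extreme values of its averages therefore tend to
\[
\pm\rho_*\frac{q-1}{q+1}=\pm\frac{\rho_*}{2\lambda-1}.
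\]
This is (3).

\emph{No resonant orbit is asymptotic to $U$.} Suppose that \eqref{noMS} holds. Then \eqref{lim} holds with $\widehat G(\tau(t))$ in place of $\widehat\Phi(t)$. Along a sequence of times, the convergence holds in $h^1$ for almost every $\xi\in I$. For these $\xi$, Lemma \ref{rigid} shows that
\[
\sum_{p\in Q_1}|\widehat G_p(\tau,\xi)|^2-\sum_{p\in Q_2}|\widehat G_p(\tau,\xi)|^2
\]
converges as $\tau\to\infty$. This quantity is dominated by the conserved mass $\sum_p|\widehat G_p(0,\xi)|^2$, which is integrable in $\xi$. So its integral over $I$ converges too. By \eqref{noMS}, $M_1(t)-M_2(t)$ then has a limit, which contradicts (2).
\end{proof}

\section{Additional estimates}\label{SA}

We use the Gagliardo--Nirenberg inequality on the line,
\begin{equation}\label{GN}
\|\dd^af\|_{L^{2j/a}}\lesssim\|f\|_{L^\infty}^{1-a/j}\|\dd^jf\|^{a/j},\qquad 0\le a\le j .
\end{equation}

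\begin{lemma}\label{tame}
Assume $\|b\|_{L^\infty}\lesssim\beta$. Let $\mathfrak m$ be a monomial, evaluated at $\psi b$, with $2l+1$ factors, $a$ derivatives in total, and prefactor $t^{-j}$. Then for $k\ge0$ and $2\le p\le\infty$,
\[
\|\dd^k\mathfrak m\|\lesssim t^{-j}\beta^{2l}\|\dd^{k+a}\psi b\|,\qquad \|\mathfrak m\|_{L^p}\lesssim t^{-j}\beta^{2l}\|b\|_{L^p},\qquad \|\la v\ra^m\mathfrak m\|\lesssim t^{-j}\beta^{2l}\|\la v\ra^mb\| .
\]
The same holds after any number of derivatives in $y$. In particular, each of these norms of $h(t,\psi b)$ is at most a constant times $t^{-1}\beta^2$ times the same norm of $b$.
\end{lemma}

\begin{proof}
By H\"older's inequality and \eqref{GN}, a product carrying $k+a$ derivatives is bounded in $L^2$ as if they all fell on one factor, with the other factors in $L^\infty$. The remaining bounds follow from the boundedness of the operators $\dd^a\psi$. Since $1\le l\le j$, we have $t^{-j}\beta^{2l}\le t^{-1}\beta^2$.
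\end{proof}

\begin{lemma}\label{interp}
For $0\le j\le n$,
\[
\|\omega\dd^ju\|\lesssim\kappa_1^j\big(\|\omega u\|+\kappa_1^{-n}\|\dd^nu\|\big).
\]
\end{lemma}

\begin{proof}
On an interval of length $(t\kappa_1)^{-1}$, the unweighted inequality is the rescaled interpolation inequality for Sobolev norms. The weight $\omega\le1$ varies by a bounded factor on such an interval. It remains to square and sum over a partition of $\R$.
\end{proof}

\begin{lemma}\label{corr}
There is a real quartic form $\cC(b)$, homogeneous of degree $2n-2$ in $\dd$, whose differential satisfies
\[
\cC'(b)[-i\dd^2b]=-2\Im\la\dd^nR(b),\dd^nb\ra .
\]
Assume that $\|b\|_{L^\infty}\lesssim\beta$ and $\|\dd^{n-1}b\|\lesssim\kappa_0^{n-1}$, and that $w$ obeys the same bounds multiplied by $\Lambda$. Then
\[
|\cC(b)|\lesssim\beta^2\kappa_0^{2n-2},\qquad |\cC'(b)[w]|\lesssim\Lambda\beta^2\kappa_0^{2n-2}.
\]
\end{lemma}

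\begin{proof}
We have $\la\dd^nR(b),\dd^nb\ra=\int|b|^2b\,\overline{\dd^{2n}b}\,dv\,dy$. Let $k_1,\dots,k_4$ be the $\dd$-frequencies of the four factors, so that $k_1-k_2+k_3-k_4=0$. After symmetrization, the imaginary part has symbol proportional to
\[
k_1^{2n}-k_2^{2n}+k_3^{2n}-k_4^{2n}.
\]
This polynomial vanishes when $k_1=k_2$ and when $k_1=k_4$. It is therefore divisible by
\[
k_1^2-k_2^2+k_3^2-k_4^2=2(k_1-k_2)(k_1-k_4).
\]
A suitable constant multiple of the quotient is the symbol of $\cC$. After integration by parts, no factor in $\cC$ carries more than $n-1$ derivatives. The bounds then follow from H\"older's inequality and \eqref{GN} with $j=n-1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BH} M. Bena\"im and M. W. Hirsch, Asymptotic pseudotrajectories and chain recurrent flows, with applications, J. Dynam. Differential Equations 8 (1996).
\bibitem{CS} N. Camps and G. Staffilani, Modified scattering for the cubic Schr\"odinger equation on Diophantine waveguides, arXiv:2404.16817.
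\bibitem{CN} T. Cazenave and I. Naumkin, Modified scattering for the critical nonlinear Schr\"odinger equation, J. Funct. Anal. 274 (2018).
\bibitem{Ch1} X. Chen, Failure of fixed-profile modified scattering and generalized modified scattering for the 1D defocusing cubic NLS, arXiv:2608.02534.
\bibitem{Ch2} X. Chen, Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus, arXiv:2611.24906.
\bibitem{CKSTT1} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, A refined global well-posedness result for Schr\"odinger equations with derivative, SIAM J. Math. Anal. 34 (2002).
\bibitem{CKSTT2} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation, Invent. Math. 181 (2010).
\bibitem{DZ} P. Deift and X. Zhou, Long-time asymptotics for solutions of the NLS equation with initial data in a weighted Sobolev space, Comm. Pure Appl. Math. 56 (2003).
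\bibitem{GO} V. Georgiev and T. Ozawa, On completeness of modified wave operators for defocusing NLS, preprint.
\bibitem{GPT} B. Gr\'ebert, \'E. Paturel and L. Thomann, Modified scattering for the cubic Schr\"odinger equation on product spaces: the nonresonant case, arXiv:1502.07699.
\bibitem{HPTV} Z. Hani, B. Pausader, N. Tzvetkov and N. Visciglia, Modified scattering for the cubic Schr\"odinger equation on product spaces and applications, Forum Math. Pi 3 (2015); arXiv:1311.2275.
\bibitem{HT} Z. Hani and L. Thomann, Asymptotic behavior of the nonlinear Schr\"odinger equation with harmonic trapping, Comm. Pure Appl. Math. 69 (2016).
\bibitem{HN} N. Hayashi and P. I. Naumkin, Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations, Amer. J. Math. 120 (1998).
\bibitem{KM} M. Kawamoto and H. Mizutani, Large-data modified wave operators for the defocusing nonlinear Schr\"odinger equation in one space dimension with subcritical long-range nonlinearity, arXiv:2609.12518.
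\bibitem{Mac} R. S. MacKay, Slow manifolds, in \emph{Energy Localisation and Transfer}, World Scientific, 2004.
\bibitem{Oz} T. Ozawa, Long range scattering for nonlinear Schr\"odinger equations in one space dimension, Comm. Math. Phys. 139 (1991).
\bibitem{PTV} F. Planchon, N. Tzvetkov and N. Visciglia, On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds, Anal. PDE 10 (2017).
\bibitem{Sch} W. Schlag, Stable manifolds for an orbitally unstable nonlinear Schr\"odinger equation, Ann. of Math. 169 (2009).
\bibitem{SW} J. Shen and Y. Wu, Modified wave operators for the critical long-range nonlinear Schr\"odinger equation, arXiv:2611.31754.
\bibitem{Ta} F. Takens, Heteroclinic attractors: time averages and moduli of topological conjugacy, Bol. Soc. Brasil. Mat. 25 (1994).
\bibitem{WY} B. Wilson and X. Yu, Modified scattering of cubic nonlinear Schr\"odinger equation on rescaled waveguide manifolds, arXiv:2207.07248.
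\end{thebibliography}
\end{document}
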